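\documentclass[english,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cf}{\check f}
\newcommand{\tf}{\widetilde f}
\newcommand{\tM}{\widetilde M}
\newcommand{\oL}{\overline L}
\newcommand{\oR}{\overline R}

\newtheorem{leem}{Lemma}[section]
\newtheorem{prop}[leem]{Proposition}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{theoc}{Theorem C}

\title{Non-Contractible Periodic Orbits, Geodesic Laminations and Bounded Deviations for Surface Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism of a closed orientable surface of genus at least two, isotopic to the identity, whose contractible fixed points lie in a disk. We prove that, up to a uniformly bounded error, the displacement of any orbit segment in the universal covering consists of boundedly many moves. Each move follows a leaf of a geodesic lamination, or takes place in a subsurface filled by the closed geodesics of non-contractible periodic orbits. No invariant measure, recurrence or positive rotation speed is assumed. If $f$ has zero entropy, only the lamination is present. On the torus we deduce that a homeomorphism whose contractible fixed points form a non-empty subset of a disk has either non-contractible periodic orbits or bounded deviations in some direction. An example shows that more than one move may be needed, and disproves a conjecture of Guih\'eneuf and Tal as stated.
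\end{abstract}

\section{Introduction}

Poincar\'e's theory of circle homeomorphisms gives more than a rotation number. If $\cf$ is a lift with rotation number $\rho$, then $|\cf^n(z)-z-n\rho|\le 1$ for all $z$ and $n$. Much of rotation theory on surfaces is an attempt to recover such uniform estimates, known as \emph{bounded deviations}, or to account for their failure by periodic orbits.

On the torus the number $\rho$ is replaced by the rotation set \cite{MZ}. Deviations from this set are bounded when it has interior \cite{AZ,LT1}. When it is a non-degenerate segment and there is a periodic point, they are bounded in the perpendicular direction \cite{GKT,Da,ST}. When it is $\{0\}$, they can be unbounded in every direction \cite{KT}. These last examples have a very large set of fixed points, which suggests assuming that the fixed points lie in a disk.

Under this assumption, a second line of work shows that unbounded displacement forces non-contractible periodic orbits. See \cite{Ta,LT1,LiT} for closed surfaces, and the paper of Conejeros and Tal \cite{CT}, our starting point, for the open annulus. These results concern conservative maps, or points with some recurrence. Otherwise the dichotomy is false in this form, since an orbit of a flow can spiral towards a non-contractible homoclinic loop. For flows the right picture is that of Anosov--Weil theory, in which unbounded orbits follow simple geodesics (see \cite{AGZ}).

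In higher genus, Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL} attach tracking geodesics to the ergodic measures of positive rotation speed, and sort them into laminations and chaotic classes. Guih\'eneuf and Tal \cite{GT1,GT2} prove bounded deviations with respect to these geodesics. They also propose \cite[Conjecture 1.4 and the comment after it]{GT1} a route to classifying the homeomorphisms with inessential fixed point set and no rotational horseshoe, whose rotational behavior should be that of a flow. Tracking geodesics do not see unbounded motion at zero speed, and there may be none at all.

In this article we describe all displacements, with no assumption of recurrence or speed. Let $S=\Hy/G$ be a closed orientable hyperbolic surface, $f$ a homeomorphism of $S$ isotopic to the identity, and $\cf$ the lift to $\Hy$ that commutes with $G$. We attach two sets to $f$.

The non-contractible periodic orbits are recorded by
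$$\cP_f=\{g\in G\setminus\{1\} : \cf^n(z)=gz \text{ for some } z\in\Hy,\ n\ge1\}.$$
Group the corresponding closed geodesics into the classes generated by the relation of crossing. Each class that is not a single simple geodesic fills an open subsurface with geodesic boundary. Let $\Sigma_f$ be the union of these subsurfaces, which are disjoint and finite in number.

A \emph{chord} is an oriented geodesic segment $[z,\cf^n(z)]$ with $n\ge0$. Let $\cM_f$ be the family of minimal sets of the geodesic flow of $S$ whose geodesics lift to limits of chords. Let $\Lambda_f\subset S$ be the union of the projections of those members of $\cM_f$ that cross no member of $\cM_f$. It is a geodesic lamination, made of finitely many minimal ones.

\begin{theoa}
Suppose that the fixed point set of $\cf$ projects into an open topological disk of $S$. Then $\Lambda_f$ is disjoint from $\Sigma_f$, and there is an integer $N$ with the following property. For every $z\in\Hy$ and $n\in\Z$, the points $z$ and $\cf^n(z)$ are joined by a path made of at most $N$ geodesic segments, each of which
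\begin{itemize}
\item[(a)] has length at most $1$, or
\item[(b)] lies in a lift of a leaf of $\Lambda_f$, or
\item[(c)] lies in the closure of a connected component of the preimage of $\Sigma_f$.
\end{itemize}
\end{theoa}

The theorem does not describe the motion inside $\Sigma_f$. It says that all other unbounded motion follows a lamination. This gives the general form of the dichotomy.

\begin{theob}
Under the hypothesis of Theorem A, one of the following holds:
\begin{itemize}
\item[(1)] $f$ has two non-contractible periodic orbits, possibly equal, whose closed geodesics cross, and $f$ has a topological horseshoe;
\item[(2)] the conclusion of Theorem A holds with segments of types (a) and (b) only.
\end{itemize}
In particular (2) holds if $f$ has zero entropy, or no non-contractible periodic orbit.
\end{theob}

A branched covering transfers the result to the torus. The new case there is that of a map with rotation set $\{0\}$ which may have wandering points.

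\begin{theoc}
Let $f$ be a homeomorphism of $\T^2$ isotopic to the identity, and $\hat f$ a lift to $\R^2$ whose fixed point set is non-empty and projects into an open topological disk. One of the following holds:
\begin{itemize}
\item[(1)] there are $z\in\R^2$, $n\ge1$ and $w\in\Z^2\setminus\{0\}$ with $\hat f^n(z)=z+w$;
\item[(2)] there is $v\ne0$ such that $\langle \hat f^n(z)-z,v\rangle$ is bounded uniformly in $z$ and $n$.
\end{itemize}
Moreover (2) holds whenever the rotation set of $\hat f$ has empty interior.
\end{theoc}

Our main tools are Le Calvez's transverse foliations \cite{LC} and the forcing theory of Le Calvez and Tal \cite{LT1,LT2}. As in \cite{LT1,CT}, finitely many leaves detect all motion outside a disk. As in \cite{GT1}, periodic orbits come from forcing a trajectory with translates of another one. The difficulty is that trajectories need not stay close to their chords. We overcome it by treating the returns of a trajectory to a leaf as an interval exchange, and by measuring displacement in a metric where the motions allowed by Theorem A have bounded cost.

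Section 2 collects the facts we need on forcing and on geodesics. Section 3 chooses a foliation with finitely many distinguished closed leaves and treats the orbits that avoid them. Section 4 proves Theorems A and B, and Section 5 proves Theorem C. Section 6 gives examples. One of them shows that a single leaf does not suffice in Theorem B and that Conjecture 1.4 of \cite{GT1} fails as stated. It has wandering points, and we do not decide the conjecture for non-wandering maps.

\section{Preliminary results}

\subsection{Transverse foliations and forcing}

Let $f$ be a homeomorphism of an oriented surface, isotopic to the identity. Every identity isotopy of $f$ is homotopic to a maximal one $I$ \cite{BCL}. Let $X$ be the set of points fixed throughout $I$. By \cite{LC}, the complement of $X$ has an oriented foliation \emph{transverse to $I$}. This means that the path $I(z)$ from $z$ to $f(z)$ is homotopic, in the complement of $X$, to a \emph{transverse} path, one that crosses the leaves from right to left. We call such a path a \emph{step} of $z$. The \emph{trajectory} of an orbit segment is the concatenation of its steps.

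Let $M$ be a component of the complement of $X$, let $\tM$ be its universal covering, and let $\tf$ be the lift given by $I$. Each leaf $\phi$ of $\tM$ is a line bounding two closed half-planes $\oR(\phi)$ and $\oL(\phi)$, and $\tf$ maps $\oL(\phi)$ into its interior. Two transverse paths are \emph{equivalent} if they have lifts to $\tM$ that meet the same leaves. A path is \emph{admissible} if it is equivalent to a subpath of a trajectory.

To a compact transverse path of $\tM$ we attach two half-planes, $\oR$ of its first leaf and $\oL$ of its last leaf. Two paths \emph{intersect transversally} if they have subpaths that meet a common leaf and whose four half-planes are disjoint and alternate in the cyclic order. In $M$, or in a covering of $M$, we write $\alpha\pitchfork\beta$ if some lifts intersect transversally. This is the notion of \cite{LT1}, and it depends only on the equivalence classes.

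\begin{prop}[Le Calvez--Tal]\label{forcing}
\leavevmode
\begin{itemize}
\item[(a)] If two admissible paths $\alpha_1\alpha_2$ and $\beta_1\beta_2$ intersect transversally at the point where they are divided, then $\alpha_1\beta_2$ is admissible.
\item[(b)] Suppose that an admissible path $\alpha\beta\alpha'$ has a transverse self-intersection at the two ends of the loop $\beta$. Then $\alpha\beta^n\alpha'$ is admissible for all $n\ge1$, some periodic orbit segment has a trajectory equivalent to the loop $\beta$, and $f$ has a topological horseshoe.
\item[(c)] For every admissible path there is an admissible path with no transverse self-intersection and with the same first and last leaves.
\end{itemize}
\end{prop}

These are Propositions 19, 20, 23 and Corollary 24 of \cite{LT1}, and Theorems M and N of \cite{LT2}. We detect transverse intersections as follows.

\begin{leem}\label{odd}
Let $\alpha,\beta$ be compact transverse paths in a covering of $M$. If neither meets the leaves through the ends of the other, and their intersection number is odd, then $\alpha\pitchfork\beta$.
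\end{leem}
\begin{proof}
Some lifts to $\tM$ have odd intersection number. Each lies strictly between the end leaves of the other, so the four half-planes are disjoint. Extend both paths to proper lines inside their half-planes. This adds no intersection, so the ends of the lines alternate.
\end{proof}

\subsection{Minimal sets of the geodesic flow}

We use standard facts on geodesic laminations \cite{CB} and on curves and arcs \cite{FM}. Fix $o\in\Hy$ and write $\overline\Hy=\Hy\cup\partial\Hy$. The ends of an oriented geodesic $\ell$ are $\ell^-$ and $\ell^+$. Geodesics \emph{cross} if they meet at a non-zero angle. We write $[c]\cdot[e]$ for the algebraic intersection number of two loops of $S$.

A \emph{minimal set} is always one of the geodesic flow of $S$. Its \emph{leaves} are the oriented geodesics of $\Hy$ that project into it. It is a \emph{limit} of a sequence of oriented segments if translates of a subsequence converge to one of its leaves. The same is then true of every leaf. Every sequence of segments whose lengths tend to infinity has a limit. If $\ell',\ell$ are leaves of one minimal set, then by minimality there is a \emph{return sequence} $(g_j)$ in $G$, that is, one with
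$$g_j^{-1}\ell\to\ell',\qquad g_jo\to\ell^+,\qquad g_j^{-1}o\to\ell'^-.$$
The maps $g_j$ converge to $\ell^+$ uniformly on compact subsets of $\overline\Hy\setminus\{\ell'^-\}$.

Let $\cP\subset G\setminus\{1\}$ be invariant under conjugation, and define $\Sigma$ from $\cP$ as in the introduction. A finite family $\Gamma$ of its closed geodesics already fills $\Sigma$, cutting it into disks and boundary annuli. The closures of the components of the preimage of $\Sigma$ in $\Hy$ are the \emph{thick pieces}. They are convex and form a locally finite family. Two geodesics $\ell',\ell$ are \emph{linked} if there are $g_j\in\cP$ such that $g_jo$ tends to an end of $\ell$ and $g_j^{-1}o$ to an end of $\ell'$. If these ends differ, the axes of the $g_j$ converge to the geodesic joining them.

\begin{leem}\label{thick}
Let $\Omega_1,\Omega_2$ be minimal sets that cross. Suppose that, for each $\theta>0$, any two leaves of $\Omega_2$ that cross a leaf of $\Omega_1$ at angles in $[\theta,\pi-\theta]$ and sufficiently far apart are linked, when taken in the order of crossing. Then every leaf of $\Omega_1$ and of $\Omega_2$ lies in a thick piece.
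\end{leem}
\begin{proof}
Let $A$ be the closure of the set of unoriented axes of $\cP$. By minimality there are such pairs of leaves with $\theta$ fixed and arbitrarily far apart. They give geodesics of $A$ which are asymptotic to leaves of $\Omega_2$, and whose translates accumulate on a leaf of $\Omega_1$. So $A$ contains all leaves of both sets. A geodesic of $A$ that lies in no thick piece lifts one of the finitely many simple closed geodesics that form a class by themselves. It is then crossed by no geodesic of $A$. This is not the case for $\Omega_1$ or $\Omega_2$.
\end{proof}

\subsection{Systems and their distances}

A \emph{system} is a pair $(\cP,\cM)$, with $\cP$ as above and $\cM$ a family of minimal sets, such that:
\begin{itemize}
\item $\cM$ contains the closed geodesics of $\cP$;
\item if a member of $\cM$ crosses a member of $\cM$, all its leaves lie in thick pieces.
\end{itemize}
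The members that cross no member project onto a lamination $\Lambda$ with finitely many components, each minimal. It is disjoint from $\Sigma$. Indeed, a geodesic outside $\Gamma$ that meets $\Sigma$ without crossing $\Gamma$ spirals towards $\partial\Sigma$, so it belongs to no minimal set.

A \emph{piece} is a thick piece or a lift of a leaf of $\Lambda$. Every leaf of a member of $\cM$ lies in a piece, and so does every limit of geodesics that lie in pieces. Let $d(u,v)$ be the infimum of the costs of chains $u=u_0,\dots,u_m=v$, where a jump costs its hyperbolic length, or $1$ if both its ends lie in one piece and this is less. Geodesic polygons with a bounded number of sides are uniformly thin, which gives:
\begin{itemize}
\item[(D)] For every $R$ there is $R'$ such that, if $d(u,v)\le R$, then $[u,v]$ is a union of at most $R'$ subsegments, each of length at most $R'$ or within hyperbolic distance $R'$ of a piece. In particular the $d$-diameter of $[u,v]$ is bounded in terms of $R$.
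\end{itemize}
Two linked geodesics are asymptotic to each other or to a common limit of axes. Hence:
\begin{itemize}
\item[(L)] Linked geodesics are at $d$-distance at most $1$.
\end{itemize}
A sequence of segments is \emph{$d$-long} if the $d$-distance between their ends tends to infinity. By (D), segments that contain $d$-long subsegments are $d$-long. For any fixed $m$, $d$-long segments can be cut into $m$ $d$-long subsegments. Distances and diameters with no prefix are hyperbolic, and are measured in $\Hy$.

\begin{leem}\label{three}
Let $(\cP,\cM)$ be a system and $(s_k)$ a $d$-long sequence. Along a subsequence, one of the following holds.
\begin{itemize}
\item[(i)] Some limit of $(s_k)$ is not in $\cM$.
\item[(ii)] Two leaves $\ell'_k,\ell_k$ of a fixed member of $\cM$ cross $s_k$, in this order, and cut it into three $d$-long parts.
\item[(iii)] Two points $p_k$ and $q_k=T_kp_k$, with $T_k\in G$, cut $s_k$, in this order, into three $d$-long parts. Moreover $T_ks_k$ crosses $s_k$ at $q_k$ at an angle bounded away from $0$ and $\pi$.
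\end{itemize}
\end{leem}
\begin{proof}
We may replace $s_k$ by $d$-long subsegments. Let $\cL\subset\cM$ consist of $\Gamma$ and of one member over each component of $\Lambda$. Cut $s_k$ into $2|\cL|+3$ $d$-long subsegments. If each even-numbered one is crossed by a member of $\cL$, then (ii) holds. So assume that $s_k$ crosses no member of $\cL$.

In a thick piece, a region complementary to the lifts of $\Gamma$ touches at most one boundary line. So if $s_k$ meets a thick piece, it has an end there. After shortening, $s_k$ meets no piece. Next let $\Lambda'$ be a component of $\Lambda$ that is not a closed geodesic. Its completed complement consists of a compact set and finitely many spikes. A segment that passes close enough to $\Lambda'$ without crossing it either ends while following a boundary leaf, or follows it into a spike which it cannot leave. Either way it stays within distance $1$ of a leaf up to one of its ends. After shortening again, $s_k$ stays at a fixed positive distance from these components.

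If for some $\epsilon>0$ the $s_k$ contain subsegments of unbounded length outside the $\epsilon$-neighborhood of the pieces, then (i) holds. Otherwise any $d$-long subsegments of $s_k$ contain points whose distance to a closed leaf of $\Lambda\cup\partial\Sigma$ tends to $0$. By the pigeonhole principle we find two such points, near the same closed leaf $c$ and on the same side of it, that cut $s_k$ into three $d$-long parts.

Around each point take the maximal subsegment within distance $1$ of the corresponding lift of $c$. Call these $A_k$ and $A'_k$. Their $d$-diameters are at most $3$ and their lengths tend to infinity. Choose $T_k$ sending the first lift to the second, so that the projections of $T_kA_k$ and $A'_k$ to this line overlap at one end of each, in an interval of length between $1$ and $1+\mathrm{length}(c)$. At each end of this interval one segment is at distance $1$ from the line and the other is closer. So they cross over the interval. Up to translation and extraction, they converge to two geodesics distinct from the line and asymptotic to its two opposite ends. Hence the angle does not degenerate, and (iii) holds.
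\end{proof}

\section{Orbits that avoid the closed leaves}

In this section and the next, $f$ satisfies the hypothesis of Theorem A. Let $I$ be a maximal isotopy and $B$ a closed disk whose interior contains $X$. Let $M$ be the component of $S\setminus X$ that contains $S\setminus B$. Points outside $M$ stay in $B$ during the isotopy, so their chords are bounded and we ignore them. Let $Z_0\subset M$ be the compact set of points $z$ such that $I(z)$ is not contained in the interior of $B$. An orbit segment that avoids $Z_0$ lifts into a single lift of $B$.

\subsection{Choice of the foliation}

For isolated fixed points the next lemma goes back to Le Roux \cite{LR}. See also \cite{LS} and the appendix of \cite{GGL}. We include a proof.

\begin{leem}\label{local}
Fix a transverse foliation. For every compact $Z\subset M$ there is a compact $Z'\subset M$ such that every point of $M\setminus Z'$ has a step disjoint from $Z$.
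\end{leem}
\begin{proof}
For a leaf $\phi$ of $\tM$, let $W(\phi)$ be the closed strip between $\tf^{-1}(\phi)$ and $\phi$. A point is interior to $W(\phi)$ exactly when its step crosses $\phi$ at an interior point. This is an open condition on the point and the leaf. Hence:
\begin{itemize}
\item[($\dagger$)] a path in $W(\phi)$ that meets the boundary only at its ends can be adjusted near those ends to such a path in $W(\phi')$, for $\phi'$ close to $\phi$.
\end{itemize}
By ($\dagger$) and compactness, there is a compact $Z_1\subset M$ such that, for every $w\in\tM$ over $Z$, the strip of the leaf of $w$ is crossed by an arc $\delta_w$ from $\tf^{-1}(w)$ to $w$ lying over $Z_1$. Let $Z'$ be the set of points $z$ such that $I(z)$ meets $Z_1$.

Let $\tilde z$ lift a point $z\notin Z'$. The leaves $\phi_t$, $t\in[0,1]$, met by its step form a product $[0,1]\times\R$. Call $u\in\phi_t$ \emph{good} if $u$ or $\tf^{-1}(u)$ is joined to $\tilde z$ by a path in $W(\phi_t)$ that avoids the preimage of $Z_1$. Following the lift of $I(z)$ until it first meets $\partial W(\phi_t)$, we find a good point on each $\phi_t$. It is $\tilde z$ for $t=0$ and $\tf(\tilde z)$ for $t=1$. By ($\dagger$) it extends to a continuous choice of good points on nearby leaves.

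If $w\in\phi_t$ lies over $Z$, then $\delta_w$ separates $W(\phi_t)$, so all good points of $\phi_t$ are on one side of $w$. They therefore lie in one interval $J_t\subset\phi_t$ that avoids the preimage of $Z$. A partition of unity gives a path $t\mapsto u(t)\in J_t$ from $\tilde z$ to $\tf(\tilde z)$.
\end{proof}

Apply this to the complement of the interior of $B$, and use compactness on $Z'$. It follows that the steps can be chosen with uniformly bounded diameter. We always do so. The next proof closes up recurrent leaves, as is done in \cite{LC,LS}.

\begin{prop}\label{foliation}
There are a transverse foliation, a finite family $\cC$ of closed leaves and a finite family $\Psi$ of non-closed leaves with the following properties.
\begin{itemize}
\item[(a)] Each half of a leaf of $\Psi$ leaves every compact subset of $M$ or spirals towards a leaf of $\cC$.
\item[(b)] There are finitely many points $a_i$ on the leaves of $\cC\cup\Psi$, and closed disks $V_i\ni a_i$ covering $Z_0$, such that for lifts $\tilde a_i,\tilde z\in\widetilde V_i\subset\tM$ the trajectory from $\tf^{-1}(\tilde z)$ to $\tf(\tilde z)$ crosses the leaf of $\tilde a_i$ at an interior point.
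\end{itemize}
\end{prop}
\begin{proof}
Start with any transverse foliation. Cover $Z_0$ by disks $V_i\ni a_i$ so small that each pair $(\tf^{-1}(\tilde z),\tilde a_i)$ and $(\tilde a_i,\tf(\tilde z))$, with $\tilde z\in\widetilde V_i$, is joined by a non-constant transverse path. We will keep this property for these pairs and for all pairs $(\tilde z,\tf(\tilde z))$.

Treat the half-leaves issued from the $a_i$ one at a time. Suppose that the current one, $\lambda$, is not closed, not proper, and does not spiral towards a closed leaf. Then it accumulates at a point $w\in M$ that lies on no closed leaf. Take a flow box centered at $w$, with leaves running vertically downward.

By Lemma \ref{local}, all our pairs outside a set that is compact modulo deck transformations are joined by transverse paths avoiding the box. Each remaining pair is joined by a transverse path that avoids $w$, except possibly at an end, near which it is horizontal. Paths of this form can be adjusted to nearby pairs. So for small $\epsilon$, all our pairs are joined by paths that meet $[-\epsilon,\epsilon]^2$ in horizontal segments. We may also assume that the $a_i$, the half-leaves already treated and their limit cycles meet this square only in $\{0\}\times[-\epsilon,\epsilon]$.

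Say that $\lambda$ passes infinitely often through $(0,\epsilon)\times[-\epsilon,\epsilon]$, the first two times with abscissas $x_1,x_2$. Let $J_0\subset(0,\epsilon)$ be a compact interval containing both in its interior. On a small closed interval $J\subset J_0$ around $x_1$, the first return to $J_0$ is an increasing continuous map $P$ into the interior of $J_0$. Choose an increasing homeomorphism $h$ supported in $J_0$ that sends $\{x_1\}\cup P(J)$ into $J$. In the square, replace the leaves by the segments from $(x,\epsilon)$ to $(h(x),-\epsilon)$.

Horizontal segments remain transverse, and the earlier half-leaves are unchanged. Since $hP$ is an increasing map of $J$ into itself, the new half-leaf spirals towards a closed leaf or is closed. At the end, let $\Psi$ consist of the non-closed leaves through the $a_i$, and $\cC$ of the closed ones and the limit cycles.
\end{proof}

We fix this foliation. The leaves of $\Psi$ are proper lines of $M^\circ=M\setminus\bigcup\cC$. An orbit segment is \emph{free} if its trajectory lies in $M^\circ$.

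\subsection{Standard paths}

Choose a \emph{base point} on each leaf of $\Psi$. Every lift of that leaf then has exactly one base point. An \emph{edge} is an admissible path of $M^\circ$ between two base points whose interior avoids $\Psi$.

\begin{leem}\label{edges}
Every edge is equivalent to an edge whose diameter is bounded by a uniform constant.
\end{leem}
\begin{proof}
The edge is equivalent to a subpath $\beta$ of a trajectory. By Proposition \ref{foliation}(b), an orbit point whose two adjacent steps lie in $\beta$ is outside $Z_0$. So $\beta$ has bounded diameter. Sliding its ends along their leaves to the base points gives an edge of bounded diameter, unless an end lies far out on a half-leaf that is unbounded in $\Hy$.

Such a half-leaf spirals towards a non-contractible $C\in\cC$. Take an annulus bounded by $C$ and a closed transversal, in which it spirals. The leaves of $\Psi$ cut the interior of this annulus into finitely many half-infinite strips. If the end is far enough out, $\beta$ cannot reach the mouth of the strip it enters, so it crosses that strip from one side to the other. This leaves finitely many equivalence classes.
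\end{proof}

Fix one such representative in each class. A \emph{standard path} is an admissible concatenation of these edges, or a lift of one to $\Hy$. Every admissible path of $M^\circ$ with ends on $\Psi$ is equivalent to a standard path. Looking at the first and last visits to $Z_0$, we obtain:
\begin{itemize}
\item[(S)] The ends of a free orbit segment are at bounded distance from each other, or from the two ends of a standard path.
\end{itemize}
Standard paths meet $\Psi$ only at base points. For such paths, when they end at base points, the first hypothesis of Lemma \ref{odd} only says that neither contains an end of the other.

A minimal set is \emph{carried}, with constant $K$, if for every long enough oriented segment $[u,v]$ of a leaf some standard path starts within distance $K$ of $u$, ends within distance $K$ of $v$, and stays within distance $K$ of $[u,v]$. A path is \emph{$K$-straight} if each subpath is within Hausdorff distance $K$ of the segment joining its ends. Every limit of the segments joining the ends of $K$-straight standard paths is carried, by translates of their subpaths.

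Let $\cM_0$ be the family of carried minimal sets, and let $\cP_0\subset\cP_f$ be given by the free periodic orbits. The trajectory of such an orbit is equivalent to a periodic concatenation of edges, so its closed geodesic is carried. The goal of this section is the following result.

\begin{prop}\label{free}
The pair $(\cP_0,\cM_0)$ is a system. For its distance $d_0$, free orbit segments have uniformly bounded diameter.
\end{prop}

Until the end of the section, linking refers to $\cP_0$.

\subsection{Two crossings give periodic orbits}

\begin{leem}\label{two}
Let $\Omega$ be carried with constant $K$. Let $y$ be a standard path in $\Hy$, with a standard subpath $y'$ that precedes a standard subpath $y''$.
\begin{itemize}
\item[(a)] Let $\ell',\ell$ be leaves of $\Omega$. Suppose that $\ell'$ separates the ends of $y'$ and is at distance more than $K+1$ from them, and that the same holds for $\ell$ and $y''$. Then $\ell'$ and $\ell$ are linked.
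\item[(b)] Suppose that $y'$ and $y''$ project to loops based on a leaf $\phi\in\Psi$, whose closed geodesics cross $\Omega$. Suppose that the paths carrying $\Omega$ avoid the lifts of $\phi$. Then there are linked leaves of $\Omega$ passing within distance $K$ of $y'$ and of $y''$ respectively.
\end{itemize}
\end{leem}
\begin{proof}
(a) Let $(g_j)$ be a return sequence for $\ell',\ell$. For large $j$, take a standard path $x$ that follows $\ell$ from far before $y''$ to far beyond $g_jy'$. Write $x=x_1x_2$, dividing it at a base point roughly halfway between $y''$ and $g_jy'$. Lemma \ref{odd} gives $x_1\pitchfork y''$ and $x_2\pitchfork g_jy'$. By Proposition \ref{forcing}(a), the path that follows $y$ to the first of these intersections and then follows $x$ is admissible. It lies over $M^\circ$, and contains $y'$ and later $x_2$. By Proposition \ref{forcing}(b), $g_j\in\cP_0$.

(b) Let $T',T\in G$ send the initial points of $y',y''$ to their final points. Choose leaves $\ell',\ell$ crossing the axes of $T',T$, and take $g_j$ and $x_1x_2$ as before. The path $x_1$ has odd intersection number with the bi-infinite path $\prod_nT^ny''$, and it avoids the lifts of $\phi$. So $x_1\pitchfork T^ny''$ for some $n$. Likewise $x_2\pitchfork g_jT'^{n'}y'$ for some $n'$. Both integers are bounded, because $x$ stays near $\ell$ and $g_j^{-1}\ell\to\ell'$. We may take them independent of $j$. As in (a), $T^{-n}g_jT'^{n'}\in\cP_0$. So $T'^{-n'}\ell'$ and $T^{-n}\ell$ are the required leaves.
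\end{proof}

Suppose that two carried sets $\Omega_1,\Omega_2$ cross. Take two leaves of $\Omega_2$ as in Lemma \ref{thick}, and a path carrying a much longer segment of the leaf of $\Omega_1$. Divide it halfway between the crossings. Lemma \ref{two}(a) shows that the two leaves are linked. By Lemma \ref{thick}, $(\cP_0,\cM_0)$ is a system.

\subsection{Simple paths}

A standard path is \emph{simple} if its projection to $M$ has no transverse self-intersection. For $\phi\in\Psi$, its \emph{$\phi$-gaps} are its subpaths between consecutive visits to $\phi$. They project to loops.

\begin{leem}\label{gaps}
There is an integer $m_0$ such that the following holds for all $\phi\in\Psi$.
\begin{itemize}
\item[(a)] For every $L$ there is $K$ such that every simple path made of $\phi$-gaps of diameter at most $L$ is a concatenation of at most $m_0$ $K$-straight standard paths.
\item[(b)] Among any $2m_0+1$ $\phi$-gaps of a simple path, there are three that are homotopic in $S$, one of which, $e$, has this property: if a standard subpath of $e$ avoids $\phi$ and projects to a non-contractible loop $c$ of $S$, then $[c]\cdot[e]\ne0$.
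\end{itemize}
\end{leem}
\begin{proof}
View the gaps as arcs in the surface obtained by cutting $M^\circ$ along $\phi$. By Lemma \ref{odd} and simplicity, no two of their lifts join four distinct boundary lines in alternating order. By the bigon criterion, the gaps can be homotoped, with their ends sliding on $\phi$, to disjoint embedded arcs. We also remove all bigons between these arcs and the other leaves of $\Psi$. Each lifted arc then crosses the same lifts of those leaves as its gap, once each and positively.

Let $\sigma\subset\phi$ be a compact arc whose interior contains all the ends. Our arcs leave $\sigma$ on its left and return on its right. Sort them into isotopy classes in $S$ cut along $\sigma$, with the ends kept on their sides. The number of classes is at most a constant $m_0$ depending only on the genus. Two arcs in one class bound a rectangle, and any of our arcs inside it is in the same class.

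(b) Three of the arcs are in one class. One of them, corresponding to $e$, lies in the rectangle bounded by the other two. The loop $c$ is represented by a subarc of the middle arc followed by an arc $\tau$ of a leaf of $\Psi\setminus\{\phi\}$. It avoids $\sigma$, and being non-contractible it must leave the rectangle. So $\tau$ meets one of the outer arcs. All intersections of this representative with that arc lie on $\tau$ and have the same sign. Hence $[c]\cdot[e]\neq0$.

(a) Let $e_1,\dots,e_m$ represent the classes. Let $a(i)$ and $b(i)$ be the ranks of $e_i$ along $\sigma$ at departure and at arrival. With a suitable orientation of $S$,
$$[e_i]\cdot[e_j]=\mathbf 1_{a(j)<a(i)}-\mathbf 1_{b(j)<b(i)}.$$
Call $k\in\{1,\dots,m-1\}$ a \emph{cut} if the first $k$ classes form the same set in both orders. Suppose that the path passes once from a gap below a cut to a gap above it, and once from a gap above it to a gap below it. Lift both passages through one lift of $\phi$ in $\tM$. Their preceding lifts of $\phi$ are distinct, and so are their following ones, and the two orders are opposite. This is a transverse self-intersection. So the path passes each cut at most once. It is therefore a concatenation of at most $m_0$ subpaths, each using only the classes between two consecutive cuts.

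Consider one of these groups of classes, with ranks now counted inside it. If it has one class, the subpath repeats one element of $G$ of bounded displacement, and it is uniformly straight. Otherwise we use the suspension vector of interval exchange theory \cite{Ve}. Put $\tau_j=b(j)-a(j)$ and $u=\sum_j\tau_j[e_j]$. Then
$$[e_i]\cdot u=\sum_{a(j)<a(i)}\tau_j-\sum_{b(j)<b(i)}\tau_j .$$
As the group has no cut, the first sum is positive unless $a(i)=1$, and the second is negative unless $b(i)=1$. For the same reason $a(i)=b(i)=1$ is impossible. So $[e_i]\cdot u\ge1$ for all $i$. The norm of $u$ is bounded in terms of $L$. Hence the successive base points on lifts of $\phi$ form a uniform quasi-geodesic of $\Hy$, and the Morse lemma concludes the proof.
\end{proof}

\begin{leem}\label{straight}
Any sequence of simple paths of unbounded diameter contains, for some $K$, $K$-straight standard subpaths of unbounded diameter.
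\end{leem}
\begin{proof}
Choose $\Psi'\subset\Psi$ minimal such that the standard subpaths avoiding $\Psi\setminus\Psi'$ have unbounded diameter, and let $\phi\in\Psi'$. By minimality, their $\phi$-gaps and their parts avoiding $\phi$ have bounded diameter. Apply Lemma \ref{gaps}(a).
\end{proof}

\begin{leem}\label{simple}
Simple paths have uniformly bounded $d_0$-diameter.
\end{leem}
\begin{proof}
Suppose not. Choose $\Psi'\subset\Psi$ minimal such that the simple paths avoiding $\Psi\setminus\Psi'$ have unbounded $d_0$-diameter. Consider only these paths, and fix $\phi\in\Psi'$. Their $\phi$-gaps, and their parts avoiding $\phi$, have bounded $d_0$-diameter.

\emph{First case: for some $L$, the paths made of gaps of diameter at most $L$ have unbounded $d_0$-diameter.} By Lemma \ref{gaps}(a), there are $K$-straight simple paths $y_k$ whose ends are joined by $d_0$-long segments $s_k$. Apply Lemma \ref{three}. Alternative (i) is impossible, since every limit is carried. In the other alternatives, write $y_k=y'y''$, dividing it near a point that cuts the middle part of $s_k$ into two $d_0$-long halves. In (ii), Lemma \ref{two}(a) shows that $\ell'_k$ and $\ell_k$ are linked for large $k$, contrary to (L). In (iii), Lemma \ref{odd} gives $T_ky'\pitchfork y''$, contrary to simplicity.

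\emph{Second case: there is no such $L$.} Then for every $k$ some path has $2m_0+1$ gaps of diameter at least $k$, pairwise at $d_0$-distance at least $k$. Let $e_k$ be the gap given by Lemma \ref{gaps}(b). By Lemma \ref{straight}, after extraction, $e_k$ contains a $K$-straight standard subpath $x_k$ that avoids $\phi$ and whose diameter tends to infinity. After translation and extraction, the segments joining the ends of $x_k$ converge to a leaf $\ell$ of a minimal set $\Omega$. This set is carried by paths avoiding $\phi$.

If the closed geodesic of $e_k$ crosses $\Omega$, apply Lemma \ref{two}(b) to two of the three homotopic gaps. By (L), their $d_0$-distance is bounded independently of $k$. So, discarding finitely many terms, no $e_k$ has a closed geodesic crossing $\Omega$. The classes $[e_k]$ span a subspace of $H_1(S;\R)$. Choose finitely many of these closed geodesics whose classes span it. Each is disjoint from the projection of $\Omega$, or is simple and equal to that projection. So there is a neighborhood $U$ of the projection of $\Omega$ such that
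$$[c]\cdot[e_k]=0\quad\text{for every loop $c$ in $U$ and every $k$.}$$

Let $(g_j)$ be a return sequence for $\ell,\ell$. After extraction, for all $i<j$ the element $g_jg_i^{-1}$ is non-trivial and, by the closing lemma for the geodesic flow, its closed geodesic lies in $U$. The points $g_jo$ are at bounded distance from $\ell$. So there is a finite set $E$ of base points such that, for each $j$, the path $x_k$ meets $g_jE$ for all large $k$. Taking $|E|+1$ values of $j$ and one large $k$, we find $b\in E$ and $i<j$ such that $x_k$ contains $g_ib$ and $g_jb$. The subpath between them projects to a non-contractible loop homotopic into $U$. This contradicts the choice of $e_k$.
\end{proof}

\subsection{End of the proof of Proposition \ref{free}}

By (S), it is enough to bound the $d_0$-distance between the ends of a standard path $y$ in $\Hy$. Apply Proposition \ref{forcing}(c) to the homeomorphism $\cf$ of $\Hy$. The resulting path has the same end leaves. It avoids the lifts of $\cC$, because they separate $\Hy$ and can be crossed in one direction only. So we may assume, without changing its ends, that $y$ has no transverse self-intersection in $\Hy$.

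Cut $y$ into \emph{blocks}, each being the shortest non-simple standard initial subpath of what remains, and a simple remainder. By Lemma \ref{simple}, all these have bounded $d_0$-diameter. The $i$-th block contains a subpath $\beta_i$, from a point $w_i$ to $T_iw_i$, that projects to a loop at a transverse self-intersection. Here $T_i\neq1$, so $T_i\in\cP_0$. Let $\ell_i$ be its axis and $\lambda_i=\prod_{n\in\Z}T_i^n\beta_i$. This path contains base points, since it is equivalent to an unbounded free trajectory. The segment $[w_i,T_iw_i]$ passes within a distance of $\ell_i$ that depends only on the systole of $S$. By (D), there is $R_0$ independent of $y$ such that every point of $\lambda_i$ is within $d_0$-distance $R_0$ of $\ell_i$.

There is $m_1$, depending only on the genus, such that in any list of $m_1$ closed geodesics either two terms cross, or three terms are the same simple geodesic. Suppose that the ends of $y$ are very far apart for $d_0$. We can then select $m_1$ blocks whose axes are pairwise at $d_0$-distance more than $1$. We can also enclose them in non-overlapping standard subpaths whose ends $u_i,v_i$ are as $d_0$-far from $\ell_i$ as we wish. By (D), we may require that the geodesic rays from $u_i$ and $v_i$ pointing directly away from $\ell_i$ stay at $d_0$-distance more than $R_0$ from $\ell_i$. We will contradict (L) by showing that two selected axes are linked.

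Let $i<j$ be selected. By Proposition \ref{forcing}(b), we may insert $n$ more copies of $\beta_i$ and $n'$ more copies of $\beta_j$. Lift the resulting admissible path so that the part between the two loops is unchanged. It contains a path $Y_i$ from $T_i^{-n}u_i$ to $v_i$, and later a path $Y_j$ from $u_j$ to $T_j^{n'}v_j$. These follow $\lambda_i$ and $\lambda_j$, apart from end portions whose size is independent of $n,n'$. Any $g\ne1$ with $gY_i\pitchfork Y_j$ belongs to $\cP_0$.

Suppose first that $h\ell_i$ crosses $\ell_j$ for some selected $i<j$ and some $h\in G$. By Lemma \ref{odd}, long subpaths of $h\lambda_i$ and $\lambda_j$ intersect transversally. So $T_j^ahT_i^a\in\cP_0$ for all large $a$, and this sequence links $\ell_i$ and $\ell_j$.

Otherwise three selected axes lift the same simple closed geodesic. For two of them, $i<j$, the points $u_i$ and $u_j$ lie on the same side of it. Let $h\in G$ send $\ell_i$ to $\ell_j$. The ends of $hY_i$ and those of $Y_j$ project onto the ends of two intervals of $\ell_j$. We can choose $n,n',h$ so that the four projections are pairwise as far apart as we wish, and so that:
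\begin{itemize}
\item if at least one path has its ends on opposite sides of $\ell_j$, then the interval of one such path lies inside the other interval;
\item if all four ends are on the same side, the intervals overlap without being nested.
\end{itemize}
Extend both paths by the rays pointing away from $\ell_j$. The rays of each miss the other extended path, and the four ends alternate on $\partial\Hy$. By Lemma \ref{odd}, $hY_i\pitchfork Y_j$. Since $hv_i$ and $u_j$ can be taken arbitrarily far apart, infinitely many $h\in\cP_0$ send $\ell_i$ to $\ell_j$. A sequence of them links these axes. \qed

\section{Proof of Theorems A and B}

A contractible leaf of $\cC$ separates $S$, so an orbit crosses it at most once. A lift $C\subset\Hy$ of a non-contractible one is a line within a uniform Hausdorff distance $\delta$ of a geodesic, which we call its \emph{wall}. Distinct walls are disjoint, and a ball of given radius meets boundedly many of them. An orbit of $\cf$ crosses $C$ at most once, and
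$$\cf(\oL(C))\subset\oL(C),\qquad \cf^{-1}(\oR(C))\subset\oR(C).$$
We extend $\cf$ by the identity on $\partial\Hy$. In this section, linking refers to $\cP_f$.

\subsection{Chords between walls}

\begin{leem}\label{between}
The subsegments of chords that cross no wall have uniformly bounded $d_0$-diameter.
\end{leem}
\begin{proof}
Let $s'$ be such a subsegment of $s=[z,\cf^n(z)]$. Project the orbit orthogonally to the geodesic containing $s$. Recall that if two points have projections at least $1$ apart, the segment joining them passes uniformly close to every point between these projections. By Proposition \ref{free} and (D), each free stretch of the orbit has a projection of bounded $d_0$-diameter.

Remove a segment of large fixed length from each end of $s'$, and call the rest $s''$. Suppose that a step meets a line $C$ and starts at a point projecting into $s''$. Since $z\in\oR(C)$ and $\cf^n(z)\in\oL(C)$, the wall of $C$ crosses $s$ or passes within distance $\delta$ of an end of $s$. Either way it comes within distance $\delta$ of a point of $s$ that is not interior to $s'$. It also contains a point that projects near $s''$. So it passes within bounded distance of an end of $s'$.

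Hence only boundedly many steps that start over $s''$ meet lifts of $\cC$. The orbit has a stretch whose projection runs inside $s''$ from near one end to near the other. This stretch consists of boundedly many free stretches and single steps. So the ends of $s'$ are at bounded $d_0$-distance, and (D) concludes the proof.
\end{proof}

\subsection{Barriers}

A \emph{barrier} is a pair of disjoint half-planes $P=\oR(C)$ and $Q=\oL(C')$, bounded by such lines, with $\cf^n(P)\cap Q\neq\emptyset$ for some $n\ge1$, hence for all larger $n$. A geodesic $\ell$ \emph{splits} it if the closures of $P$ and $Q$ in $\overline\Hy$ lie in different components of $\overline\Hy\setminus\overline\ell$. In the next lemma only the two ends of an orbit segment are used.

\begin{leem}\label{barrier}
Let $\ell$ be a limit of chords that splits a barrier $(P,Q)$. Let $(P_j,Q_j)$ be translates of one barrier, which are split by $\ell$ and converge to $\ell^+$. Then $(P,Q_j)$ is a barrier for all large $j$.
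\end{leem}
\begin{proof}
Choose $n$ such that $\cf^n(P)\cup Q$ and all the sets $\cf^n(P_j)\cup Q_j$ are connected. Let $Y$ and $Y_j$ be their closures in $\overline\Hy$. Each separates $\ell^-$ from $\ell^+$. For large $j$, the set $Y_j$ lies in the component of $\ell^+$ in $\overline\Hy\setminus Y$.

Choose a chord $[z,\cf^k(z)]$ with $z$ in the component $E$ of $\ell^-$ in $\overline\Hy\setminus Y$, and $\cf^k(z)$ in the component of $\ell^+$ in $\overline\Hy\setminus Y_j$. The continuum $\cf^{-k}(Y_j)$ separates $z$ from $\ell^-$, so it meets $E$. Its points at infinity are those of $Y_j$, which are outside $E\cup Y$. So it meets $Y$ at a point of $\Hy$.

Now $\cf^{n-k}(P_j)\subset\cf^n(P_j)$ is disjoint from $Y$. Also $\cf^{-k}(Q_j)$ is disjoint from $Q$, because $\cf^k(Q)\subset Q$. Hence $\cf^{-k}(Q_j)$ meets $\cf^n(P)$.
\end{proof}

Take two barriers whose four half-planes have disjoint closures in $\overline\Hy$ and alternate. For each, take a transverse path from the boundary of its first half-plane to that of its second. Neither path meets the half-planes of the other barrier, since their boundaries can be crossed in one direction only. By Lemma \ref{odd}, the two paths intersect transversally.

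\begin{leem}\label{walls}
Suppose that an orbit crosses three lines $C_0,C_1,C_2$ in this order. Let $\ell',\ell$ be leaves of a member of $\cM_f$ such that $\ell'$ splits $(\oR(C_0),\oL(C_1))$ and $\ell$ splits $(\oR(C_1),\oL(C_2))$. Then $\ell'$ and $\ell$ are linked.
\end{leem}
\begin{proof}
Let $(g_j)$ be a return sequence, and put $P_j=g_j\oR(C_0)$ and $Q_j=g_j\oL(C_1)$. For large $j$ these barriers are split by $\ell$, and they converge to $\ell^+$. The leaf $\ell$ also splits $(\oR(C_0),\oL(C_2))$. By Lemma \ref{barrier}, for all large $k$ some trajectory crosses $C_0$, $C_1$ and $g_kC_1$ in this order. Let $\gamma_1$ and $\gamma_2$ be its subpaths between these crossings.

Fix a large $j$ and take $k$ much larger. The barriers $(P_j,Q_j)$ and $(\oR(C_1),Q_k)$ then have disjoint closures and alternate. So $g_j\gamma_1\pitchfork\gamma_2$, and $g_j\in\cP_f$ by Proposition \ref{forcing}(b).
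\end{proof}

\begin{leem}\label{system}
The pair $(\cP_f,\cM_f)$ is a system. If $d$ is its distance, then the number of walls crossed by $d$-long subsegments of chords tends to infinity.
\end{leem}
\begin{proof}
Call the pieces of $(\cP_0,\cM_0)$ the \emph{$0$-pieces}. Since $\cP_0\subset\cP_f$, each thick $0$-piece lies in a thick piece of $\cP_f$.

Let $\Omega_1,\Omega_2\in\cM_f$ cross, and suppose first that one of them, say $\Omega_1$, crosses a wall. By minimality, each leaf of $\Omega_1$ crosses walls at a definite angle with bounded gaps. Given $\ell',\ell$ as in Lemma \ref{thick}, choose such walls far before $\ell'$, halfway between $\ell'$ and $\ell$, and far after $\ell$. The leaf of $\Omega_1$ is a limit of chords, so some orbit crosses the three corresponding lines in order. Lemmas \ref{walls} and \ref{thick} show that all leaves of $\Omega_1$ and $\Omega_2$ lie in thick pieces.

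Suppose now that neither crosses a wall. A compact segment of one of their leaves is a limit of subsegments of chords that cross at most one wall. By Lemma \ref{between}, these leaves have bounded $d_0$-diameter. By (D), they have arbitrarily long segments at bounded distance from $0$-pieces. Passing to a limit, and using convexity and minimality, every leaf lies in a $0$-piece. A leaf of the lamination of $(\cP_0,\cM_0)$ crosses no geodesic that lies in a $0$-piece. So the $0$-pieces in question are thick. This proves the first assertion.

Finally, suppose that $d$-long subsegments of chords cross boundedly many walls. By Lemma \ref{between} and (D), they have $d$-long subsegments at bounded distance from $0$-pieces. These $0$-pieces cannot be thick. After extraction, they lift leaves of one minimal lamination. A limit of the subsegments belongs to $\cM_f$ and projects onto this lamination. So these leaves lie in pieces of $(\cP_f,\cM_f)$, and the subsegments are not $d$-long, a contradiction.
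\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{system}, $\Lambda_f$ is disjoint from $\Sigma_f$. Since pieces are convex, it remains to show that $d(z,\cf^n(z))$ is bounded. Suppose that $(s_k)$ is a $d$-long sequence of chords, and apply Lemma \ref{three}. Alternative (i) is excluded by the definition of $\cM_f$.

By Lemma \ref{system}, any $d$-long part of $s_k$ is crossed, for large $k$, by a wall that misses any fixed number of prescribed balls of fixed radius. We always include the balls of radius $\delta$ about the ends of $s_k$, so that the orbit crosses the corresponding line. If the wall misses a large ball about a point of $s_k$, the side of the line away from that point is seen from it under a small angle.

In alternative (ii), prescribe large balls about the four points of $s_k$ at distance $1$ from $\ell'_k$ or from $\ell_k$. Seen from such a point, the leaf makes a definite angle with the direction in which $s_k$ moves away from it. Choose a wall in each of the three $d$-long parts of $s_k$ outside the $1$-neighborhoods of the two leaves. The hypotheses of Lemma \ref{walls} hold. So $\ell'_k$ and $\ell_k$ are linked, contrary to (L).

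In alternative (iii), prescribe large balls about $p_k$ and $q_k$. Choose lines $C_1,\dots,C_4$, crossed in this order, whose walls cross $s_k$ as follows: one before $p_k$, two between $p_k$ and $q_k$, and one after $q_k$. Seen from $q_k$, the half-planes of the barriers
$$(T_k\oR(C_1),T_k\oL(C_2))\quad\text{and}\quad(\oR(C_3),\oL(C_4))$$
lie in four disjoint sectors, and they alternate. So $T_k\in\cP_f$ by Proposition \ref{forcing}(b). The broken line $\bigcup_nT_k^n[p_k,q_k]$ has long sides and non-degenerate angles, so it is a uniform quasi-geodesic. Hence $p_k$ and $q_k$ are at bounded distance from the axis of $T_k$, which lies in a piece. This contradicts $d(p_k,q_k)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $\Sigma_f$ is empty, (2) holds. Otherwise two periodic orbits have crossing geodesics. If both are free, their geodesics are carried, and the proof of Lemma \ref{two}(a) produces an admissible path with a transverse self-intersection. If one is not free, it crosses infinitely many nested lines, so its axis crosses a wall. The proof of Lemma \ref{walls}, applied as in Lemma \ref{system}, then produces such a path. Proposition \ref{forcing}(b) gives a horseshoe, and hence positive entropy.
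\end{proof}

\section{Proof of Theorem C}

Assume that (1) fails. Let $I$ be a maximal isotopy that lifts to an isotopy from the identity to $\hat f$. As $\hat f$ has a fixed point, $I$ fixes some point $p$. Make the torus a hyperbolic orbifold $O=\Hy/\Delta$ with one cone point, of order $3$, at $p$. Let $G$ be a torsion-free normal subgroup of finite index in $\Delta$, and $S=\Hy/G$.

The isotopy lifts through the branched covering $\Hy\to\R^2$. Its time-one map $\cf$ commutes with $\Delta$ and induces a homeomorphism $f'$ of $S$. The disk in the hypothesis lifts to finitely many disjoint disks of $S$, and a compact subset of their union lies in a single disk. So Theorem A applies to $f'$.

\begin{leem}
The set $\cP_{f'}$ is empty.
\end{leem}
\begin{proof}
An element of $\cP_{f'}$ has infinite order in $\Delta$. It is represented by the trajectory $A$ of a periodic orbit of $f$, for a foliation transverse to $I$. Since (1) fails, $A$ lifts to a loop $\hat A$ of $\R^2$. Let $M$ be the component of the domain of the foliation that contains $A$. Give $M$ a complete hyperbolic metric without cusps, and let $\hat A^*\subset\R^2$ be the corresponding lift of the closed geodesic of $A$.

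Suppose that $\hat A^*$ meets $\hat A^*+w$, with $w\in\Z^2\setminus\{0\}$. Being compact, they are distinct, so they cross. Then $\hat A$ and $\hat A+w$ have lifts $\alpha,\alpha'$ to $\tM$, invariant under deck transformations $T,T'$ whose axes cross and which act trivially on $\R^2$.

Along a leaf of $\R^2$, the winding number of a transverse loop is bounded and changes in the same direction at each crossing. So a leaf that meets such a loop is not closed, and meets it finitely many times. Let $\phi$ be a leaf met by $\alpha$. If $\alpha'$ met infinitely many leaves $T^j\phi$, two of them would differ by a power of $T'$. A non-trivial power of $T$ would then be a power of $T'$, which is absurd. The same holds with the roles exchanged. So Lemma \ref{odd} applies to long subpaths of $\alpha$ and $\alpha'$. Proposition \ref{forcing}(b) then gives (1), with the vector $\pm w$.

Hence $\hat A^*$ is disjoint from its translates. So is its union with the bounded components of its complement, since two translates cannot be nested. This union has a disk neighborhood containing at most one lift of $p$. Thus $A$ has finite order in $\Delta$, a contradiction.
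\end{proof}

So $\Sigma_{f'}$ is empty. By Theorem A it is enough to show that the lifted leaves of $\Lambda_{f'}$ project in $\R^2$ within uniformly bounded distance of lines with a common direction. We may assume that $\Lambda_{f'}$ is not empty.

The set of chords is $\Delta$-invariant, so the lift of $\Lambda_{f'}$ is too. It avoids the cone points, since a rotation of order $3$ would create a crossing. It thus defines a lamination $\Lambda$ of $O$. Being a finite union of minimal laminations, $\Lambda$ has a transverse measure of full support. Let $c$ be a simple closed geodesic of $O$. Its complement is an annulus with one cone point, which contains no minimal lamination. So either $\Lambda=c$, and we are done, or $c$ cuts all leaves into arcs of bounded length.

An arc with both ends on one side of $c$ cuts off a disk containing the cone point. Both sides of $c$ have the same measure, so if there were such arcs on one side there would be some on the other, and they would cross. Hence all arcs go across the annulus. Choose coordinates in which $c$ is vertical. The lifted arcs are disjoint, so they define an increasing map $h$ of a $\Z$-invariant subset of $\R$ to itself, commuting with integer translations. Poincar\'e's argument gives $\rho$ such that $|h^n(y)-y-n\rho|\le1$ for all $y$ and $n$. This proves (2).

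For the last assertion, the rotation set is $\{0\}$ or a non-degenerate segment. In the first case (1) fails, so (2) holds. In the second case, as $f$ has a periodic point, deviations perpendicular to the segment are bounded by \cite{Da,ST}. \qed

\section{Examples}

The hypothesis on the fixed points cannot be dropped from Theorem C. Koropecki and Tal \cite{KT} construct a smooth area-preserving map with rotation set $\{0\}$ whose deviations are not uniformly bounded in any direction.

The lamination cannot be recovered from invariant measures. Slow down a minimal linear flow of $\T^2$ so that it stops at one point, and so that the Dirac mass there is its only invariant probability measure. The time-one map has one fixed point, no other periodic point, and unbounded orbits in the plane. Its lift $f'$ to the surface of Section 5 has $\Lambda_{f'}\neq\emptyset$, although all its invariant measures have zero rotation speed.

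Our last example concerns Conjecture 1.4 of \cite{GT1}. Suppose that the contractible fixed points form an inessential set, and that a closed geodesic $\gamma$ is the tracking geodesic of an ergodic measure of positive speed. The conjecture asserts that if an orbit crosses a large enough neighborhood of a lift of $\gamma$, then the geodesic of some periodic orbit meets $\gamma$.

\begin{prop}
On the surface of genus two there are a homeomorphism $f$ isotopic to the identity, with finitely many contractible fixed points, and a simple closed geodesic $\gamma$ such that:
\begin{itemize}
\item[(1)] $\gamma$ is the tracking geodesic of an ergodic measure of positive speed;
\item[(2)] $\Sigma_f$ is empty, and the geodesics of all periodic orbits are disjoint from $\gamma$;
\item[(3)] some orbit of $\cf$ crosses every bounded neighborhood of a lift of $\gamma$, and is not at bounded distance from any single lift of a leaf of $\Lambda_f$.
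\end{itemize}
\end{prop}
\begin{proof}
Take a flow on a torus with one repelling and one attracting closed orbit, all other orbits going from the first to the second. In a flow box away from them, create a saddle and a sink. Remove a small disk around the sink, with boundary transverse to the flow, and call the result $S_-$. Every orbit that reaches $\partial S_-$, except one separatrix, comes from the repelling closed orbit. Let $S_+$ be a copy with the flow reversed. Join the two by an annulus $A=\R/\Z\times[-1,1]$ on which the flow is vertical with speed $1/10$. Let $\gamma$ be the geodesic homotopic to the core of $A$.

Let $h_0$ be a Denjoy homeomorphism of $\R/\Z$, with minimal Cantor set $E$. Include it in a continuous family of homeomorphisms $h_y=h_{-y}$ equal to the identity for $|y|\ge1/2$. Using the flat metric of $A$, put
$$\psi(x,y)=\min\left\{\tfrac1{10},\ \tfrac15\,\mathrm{dist}\big((x,y),E\times\{0\}\big)\right\}.$$
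Replace the time-one map on $\{|y|\le1/2\}$ by $(x,y)\mapsto(x,y+\psi(x,y))$, and follow it by $(x,y)\mapsto(h_y(x),y)$. The resulting homeomorphism $f$ is isotopic to the identity.

The invariant measure on $E\times\{0\}$ turns around $A$ at an irrational speed, which gives (1). Elsewhere in $A$ the height increases strictly. So the periodic points are the two saddles and possibly points of the four closed orbits. These orbits are homotopic to two disjoint simple geodesics $\alpha_-$ and $\alpha_+$, both disjoint from $\gamma$. This gives (2).

The orbit of $(x,0)$ goes from $S_-$ to $S_+$ whenever $x\notin E$. The points whose orbits do so form a non-empty open set, so one such orbit avoids both separatrices. A lift of it tends in the past to an end of a lift of $\alpha_-$, and in the future to an end of a lift of $\alpha_+$. These ends are strictly separated by a lift of $\gamma$, and the geodesic joining them belongs to no minimal set. This gives (3).
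\end{proof}

\end{document}
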